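# The Ising Partition Function without a Degree Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

The Ising model is a basic model of pairwise interaction in statistical physics and machine learning. Given couplings $J$ and fields $h$ on a graph with $n$ nodes and $m$ edges, its partition function $Z$ is the total weight of all spin configurations. Randomized algorithms approximate $Z$ in polynomial time throughout the uniqueness regime. The known deterministic algorithms take time $n^{O(\log\Delta)}$, where $\Delta$ is the maximum degree, and so are polynomial only for bounded degree. We remove this restriction with Cumulant Push (CP), an algorithm that applies the thresholded pushes of single-target Personalized PageRank to the cumulants of the spins. CP gives a deterministic fully polynomial-time approximation scheme for the Ising model at any fixed gap from the uniqueness threshold, on graphs of every degree. At a higher temperature, CP runs in $\tilde O(mn/\varepsilon)$ time, and randomizing the pushes reduces this to $\tilde O(n\sqrt m/\varepsilon)$. This beats the quadratic cost of counting by sampling, with exponents that do not depend on the degree.

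## 1 Introduction

**Table 1: Time to approximate the Ising partition function. The gap $\eta>0$ is a constant.**

| | Condition | Earlier work | This paper |
|---|---|---|---|
| Deterministic | $\lVert J\rVert\le 1-\eta$ | $(n/\varepsilon)^{O(\log\Delta)}$ [22, 24]; $n^{O(\log(n/\varepsilon))}$ [4] | $(n/\varepsilon)^{O(1)}$ |
| Deterministic | $\lVert J\rVert\le 1/100$ | as above | $\tilde O(mn/\varepsilon)$ |
| Randomized | $\lVert J\rVert\le 1/100$ | $\tilde O(n^2/\varepsilon^2)$ spin updates [18]; $\tilde O(n^{2-\delta(\Delta)})$ for constant $\Delta,\varepsilon$ [7] | $\tilde O(n\sqrt m/\varepsilon)$ |

The *Ising model* describes $n$ spins that interact in pairs. Given a node set $V$, a real symmetric matrix $J$ with zero diagonal, and a real vector $h$, its *partition function* is

$$Z=\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\sum_{u<v}J_{uv}\sigma_u\sigma_v+\sum_v h_v\sigma_v\Big).$$

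The pairs with $J_{uv}\neq0$ form a graph with $m$ edges and maximum degree $\Delta$. We measure the strength of the interaction by $\|J\|=\max_v\sum_u|J_{uv}|$. The condition $\|J\|<1$ is the classical high-temperature condition of Dobrushin.

Algorithms for approximating $Z$ fall into four main families: 1) Markov chain Monte Carlo, which is randomized and takes at least quadratic time; 2) correlation decay, which is deterministic; 3) polynomial interpolation, which is also deterministic; and 4) local marginal estimators, which are randomized and subquadratic. In the last three families, the exponent of the running time depends on $\Delta$. This paper shows that the dependence can be removed.

### 1.1 Motivations and Concrete Applications

We begin with three settings in which the degree is large. Section 5 states what our algorithm gives for each.

**The uniqueness regime.** Suppose that $|J_{uv}|\le\beta$ for all $u,v$. For fixed $\Delta\ge3$, there is a deterministic approximation scheme if $(\Delta-1)\tanh\beta<1$ [22, 24]. If $(\Delta-1)\tanh\beta>1$, there is no efficient scheme, even a randomized one, unless NP = RP [10, 17]. When $\Delta$ grows with $n$, the known deterministic algorithms are only quasi-polynomial. This is so even for $\beta=c/\Delta$ with an arbitrarily small constant $c>0$.

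**Long-range interactions.** In many physical models, $J_{uv}$ decays as a power of the distance between $u$ and $v$. The norm $\|J\|$ can then be small although the graph is complete.

**Marginal inference.** Conditional probabilities in a graphical model are ratios of partition functions. Models learned under an $\ell_1$ constraint come with a bound on $\|J\|$ but with no bound on the degree.

**Theoretical motivations.** Local expansions of $\log Z$ must be carried to depth $k\approx\log n$. At that depth they have about $\Delta^k$ terms per node, each of size about $(\|J\|/\Delta)^k$. Every term is negligible, but their sum is not. Listing the terms takes quasi-polynomial time, and sampling them saves little over plain Monte Carlo when $\Delta$ is large. This raises two questions. Is there a deterministic polynomial-time scheme for unbounded degrees? Can the quadratic barrier of counting by sampling [1, 7] be beaten by a power that does not depend on the degree?

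### 1.2 Problem Definition and Contributions

**Problem definition.** We approximate $Z$ within a factor $e^{\pm\varepsilon}$.

**Definition 1.1 (Deterministic approximation).** Given $J$, $h$ and $\varepsilon\in(0,1/2]$, return a number $\hat f$ with $|\hat f-\log Z|\le\varepsilon$. A deterministic algorithm that does so in time polynomial in the input size and $1/\varepsilon$ is an *FPTAS*.

**Definition 1.2 (Randomized approximation).** Given the same input, return a number $\hat f$ such that $|\hat f-\log Z|\le\varepsilon$ with probability at least $2/3$.

Isolated nodes factor out of $Z$, so we assume $m\ge n/2$. Running times count arithmetic operations, and $\tilde O$ hides powers of $\log(n/\varepsilon)$. We solve both problems with one algorithm, Cumulant Push (CP). Its guarantees hold for couplings of either sign and for arbitrary fields.

- For every fixed $\eta>0$, CP gives an FPTAS for all Ising models with $\|J\|\le1-\eta$. Consequently there is an FPTAS for $(\Delta-1)\tanh\beta\le1-\eta$ whose exponent does not depend on $\Delta$. To the best of our knowledge, no FPTAS was known under the sole condition $\|J\|\le c$, for any constant $c>0$. The constant $1$ is best possible unless NP = RP.

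- For $\|J\|\le1/100$, CP takes $\tilde O(mn/\varepsilon)$ time deterministically and $\tilde O(n\sqrt m/\varepsilon)$ time with randomized pushes. The second bound is $\tilde O(n^{3/2}/\varepsilon)$ for bounded average degree. For dense graphs and constant $\varepsilon$, it is nearly linear in the input size.

The first result answers the first question up to the threshold, although its exponent grows quickly as $\eta\to0$. The second result answers the second question only in the smaller range stated.

## 2 Preliminary

**Table 2: Notation.**

| Notation | Description |
|---|---|
| $d(v)$ | one plus the degree of $v$ |
| $Z(z)$ | the partition function with $J$ replaced by $zJ$, for $z\in\mathbb C$ |
| $U(z)$ | $Z'(z)/Z(z)$ |
| $K$ | the scaled couplings $zJ$ |
| $R_w$ | the rectangle $-w\le\operatorname{Re}z\le1+w$, $\lvert\operatorname{Im}z\rvert\le2w$ |
| $\theta$, $\lambda(v)$ | the error parameter and the sampling function of CP |

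Note that $Z(0)=\prod_v2\cosh h_v$ and $\log Z=\log Z(0)+\int_0^1U(z)\,dz$.

### 2.1 Existing Methods

**Markov chain Monte Carlo** estimates $Z$ from $\tilde O(n/\varepsilon^2)$ samples by annealing [18]. For $\|J\|\le1-\eta$, each sample takes $\tilde O(n)$ updates of the Glauber dynamics.

**Correlation decay** [22, 24] computes a marginal on a tree of self-avoiding walks, cut at depth $O(\log(n/\varepsilon))$. The tree has $(n/\varepsilon)^{O(\log\Delta)}$ nodes.

**Polynomial interpolation** [3] recovers $\log Z(1)$ from $O(\log(n/\varepsilon))$ Taylor coefficients of $\log Z(z)$ at $0$. It needs a zero-free region, which Barvinok and Barvinok established. We use the following form of their theorem and prove it in the appendix for completeness.

**Proposition 2.1 (after [4]).** *If $\|J\|\le1-\eta$ and $w=\eta^2/64$, then $Z(z)\ne0$ for all $z\in R_w$.*

Direct enumeration finds the coefficients in $n^{O(\log(n/\varepsilon))}$ time. The method of Patel and Regts [15] makes such computations polynomial when $\Delta$ is bounded.

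**Local marginal estimators** were used by Anand, Feng, Freifeld, Guo and Wang [1] to count in subquadratic time. Chen, Chen, Liu and Zhang [7] obtained $\tilde O(n^{2-\delta})$ time for bounded-degree Ising models with $\|J\|$ up to about $1/4$. Their range of temperatures is wider than that of our second result, but their saving $\delta$ depends on $\Delta$. In their general reduction it is of order $1/\log\Delta$.

**Backward Search and RBS** compute Personalized PageRank (PPR) to a target node. Backward Search [2, 14] pushes only the entries above a threshold. The total mass bounds its work, while the largest neglected entry bounds its error. Randomized Backward Search (RBS), due to Wang, Wei, Gan, Wang and Huang [21], works level by level and applies the threshold to each individual increment. A large increment is delivered exactly. A small one is rounded without bias to zero or to the threshold, and sorted lists let the algorithm skip those rounded to zero. With the threshold at each node divided by the square root of its degree, RBS lowers the cost of all PPR values with additive error $\theta$ from $O(m/\theta)$ to $\tilde O(\sqrt{mn}/\theta)$. This push rule is the starting point of our work.

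### 2.2 Other Related Work

Jerrum and Sinclair [11] gave a randomized scheme for ferromagnetic Ising models at all temperatures. Li, Lu and Yin [13] gave an FPTAS without a degree bound for two-spin systems whose fixed parameters satisfy uniqueness at every degree. That condition excludes the Ising model. The FPTAS from coupling independence [8] needs bounded degree. For dense models, convex relaxations approximate $\log Z$ with additive error $\varepsilon n$ [16], and Yi [23] gives an FPTAS in a zero-field setting where all couplings are $O(1/n)$.

Our equations combine Callen's identity [6] with the usual rule for differentiating an expectation with respect to a field. Discarding or sampling small cluster amplitudes is a familiar heuristic in physics and chemistry [9, 19]. Randomized increments over sorted lists also appear in the linear programming algorithm of Koufogiannakis and Young [12]. Independent sampling of pushes is used in [20].

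## 3 The CP Algorithm

**High-level ideas.** A push algorithm needs two properties. The unknown vector must have bounded $\ell_1$ norm, so that few increments survive the threshold. The recursion must also be stable in a maximum norm, so that many tiny errors in different entries do no harm. The moments of the Ising model lack the first property, and the usual sums over walks or clusters lack the second.

We show that the *cumulants* have both. They satisfy a quadratic system of equations that preserves an $\ell_1$ ball and contracts a weighted maximum norm on that ball. CP iterates this system level by level with the push rule of RBS. Since the system is nonlinear, the randomized estimate is biased. The bias is about $\theta^2$ per node, however, and the errors of order $\theta$ at different nodes largely cancel.

**Cumulant polynomials.** We work with polynomials in commuting variables $x_v$, $v\in V$, subject to $x_v^2=0$. Such a polynomial is $F=\sum_{S\subseteq V}F(S)x^S$, and

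$$(FG)(S)=\sum_{A\subseteq S}F(A)\,G(S\setminus A),\qquad \partial_uF=\sum_{S\not\ni u}F(S\cup\{u\})\,x^S .$$

Fix $z$ with $Z(z)\neq0$, and let $W(\sigma)$ be the weight of $\sigma$ in $Z(z)$. For a function $g$ of the spins, define

$$\langle g\rangle=\frac{\sum_\sigma g(\sigma)W(\sigma)\prod_u(1+x_u\sigma_u)}{\sum_\sigma W(\sigma)\prod_u(1+x_u\sigma_u)}.$$

The denominator is invertible because its constant term is $Z(z)$. The coefficient of $x^S$ in $\langle g\rangle$ is the joint cumulant of $g$ and the spins in $S$. Let $X_v=\sum_uK_{vu}\sigma_u$ be the local field at $v$, and put

$$M^*_v=\langle\sigma_v\rangle,\qquad Y^*_{v,r}=\langle X_v^r\rangle .$$

Finally, let $a_{v,r}=\tanh^{(r)}(h_v)/r!$ and $P_{v,r}=a_{v,r}+(r+1)\,a_{v,r+1}\,x_v$.

**Proposition 3.1.** *If $Z(z)\ne0$ and $\|K\|\le1$, then $(M,Y)=(M^*,Y^*)$ satisfies*

$$M_v=P_{v,0}+\sum_{r\ge1}P_{v,r}Y_{v,r},\tag{1}$$

$$Y_{v,1}=\sum_uK_{vu}M_u,\tag{2}$$

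$$Y_{v,r+1}=Y_{v,1}Y_{v,r}+\sum_uK_{vu}(1-2x_uM_u)\,\partial_uY_{v,r}\qquad(r\ge1),\tag{3}$$

$$U(z)=\frac12\sum_{u,v}J_{uv}\big(M_u(\emptyset)M_v(\emptyset)+M_v(\{u\})\big).\tag{4}$$

**The push operation.** Let $\theta\in(0,1/2]$, and set

$$L=\lceil8\log_2(1/\theta)\rceil,\qquad \omega_r=2^{-r-3},\qquad \tau_{v,r}=\theta\omega_r/\lambda(v).$$

CP has a *deterministic mode*, with $\lambda(v)=d(v)$, and a *randomized mode*, with $\lambda(v)=\sqrt{d(v)}$. The randomized mode is used only for real $z$.

The operation $\mathrm{Push}(a,B,F;v,r)$ adds an approximation of $a\,x^BF$ to a polynomial $Y'_{v,r}$. Each nonzero coefficient $F(A)$ defines an *increment* $c=aF(A)$, which is treated as follows.

- If $|c|\ge\tau_{v,r}$, it is kept as it is.
- If $|c|<\tau_{v,r}$, the deterministic mode drops it. The randomized mode replaces it by $\tau_{v,r}\operatorname{sign}(c)$ with probability $|c|/\tau_{v,r}$, independently of all other choices, and drops it otherwise.

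A surviving increment is added to $Y'_{v,r}(A\cup B)$, provided that $A\cap B=\emptyset$ and $|A\cup B|\le L$.

**Sorted coefficient lists.** We sort the nonzero coefficients of each polynomial by decreasing absolute value. The large increments of a push then form a prefix of the list, and the deterministic mode stops at the end of this prefix.

The remaining increments have probabilities $p_1\ge p_2\ge\cdots$. RBS decides all of them with one random number. We need the $\ell_1$ norm to be concentrated, so we use independent subset sampling [5] instead. Split the positions into blocks $[2^j,2^{j+1})$. In block $j$, select candidates with probability $p_{2^j}$ by geometric skips, and accept candidate $i$ with probability $p_i/p_{2^j}$. For $j\ge1$, the expected number of candidates is at most twice the sum of the probabilities in block $j-1$. A push therefore examines

$$O\Big(\log(2+\text{list length})+|a|\sum_A|F(A)|/\tau_{v,r}\Big)\tag{5}$$

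entries in expectation.

**Algorithm description.** Algorithm 1 performs $L$ levels. Line 3 evaluates (1), line 5 evaluates (2), and lines 6–8 evaluate (3). Line 9 guards against a rare event in the randomized mode.

> **Algorithm 1: Cumulant Push**
>
> **Input:** $J$, $h$, a number $z$ with $\|zJ\|\le1/100$, error parameter $\theta$, and the mode
>
> **Output:** an estimate $\hat U$ of $U(z)$
>
> 1. $Y_{v,r}\gets0$ for all $v\in V$ and $1\le r\le L$.
> 2. **for** $t=0$ to $L-1$:
> 3. &emsp; For every $u$, set $M_u\gets P_{u,0}+\sum_{r=1}^LP_{u,r}Y_{u,r}$ and $G_u\gets1-2x_uM_u$.
> 4. &emsp; Sort all coefficient lists and set $Y'\gets0$.
> 5. &emsp; **for** each $v$ and each neighbor $u$ of $v$: $\mathrm{Push}(K_{vu},\emptyset,M_u;v,1)$.
> 6. &emsp; **for** each $v$, each $1\le r<L$ and each $B$ with $Y_{v,r}(B)\ne0$:
> 7. &emsp;&emsp; $\mathrm{Push}(Y_{v,r}(B),B,Y_{v,1};v,r+1)$.
> 8. &emsp;&emsp; **for** each $u\in B$ adjacent to $v$: $\mathrm{Push}(K_{vu}Y_{v,r}(B),B\setminus\{u\},G_u;v,r+1)$.
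> 9. &emsp; If the increments added to some $Y'_{v,r}$ have total absolute value above $\omega_r$, **abort** and return $0$.
> 10. &emsp; $Y\gets Y'$.
> 11. Recompute $M$ as in line 3 and **return** the right-hand side of (4).

## 4 Analysis

Theorems 4.1 and 4.2 are our main results.

**Theorem 4.1.** *For every $\eta\in(0,1)$ there is a constant $C(\eta)$ with the following property. Given $J$ and $h$ with $\|J\|\le1-\eta$, one can deterministically compute $\log Z$ with additive error $\varepsilon$ in time $(n/\varepsilon)^{C(\eta)}$.*

*More generally, fix $\Gamma\ge1$ and $w\in(0,1]$. The same holds, with an exponent $C(\Gamma,w)$, for all inputs such that $\|J\|\le\Gamma$ and $Z(z)\ne0$ on $R_w$.*

**Theorem 4.2.** *Suppose that $\|J\|\le1/100$. With $\lambda(v)=d(v)$, CP yields a deterministic approximation in $\tilde O(mn/\varepsilon)$ time. With $\lambda(v)=\sqrt{d(v)}$, it yields a randomized approximation in $\tilde O(n\sqrt m/\varepsilon)$ expected time.*

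The proofs rest on four lemmas, which use the norms

$$\|F\|_1=\sum_S|F(S)|,\qquad |F|_s=\max_Ss^{-|S|}|F(S)|\quad(s\in\{2,4\}).$$

The first lemma says that the true cumulants have bounded mass.

**Lemma 4.3.** *Let $\kappa=\|zJ\|\le1/50$. Then $Z(z)\ne0$, $\|M_v^*\|_1\le2$, $\|Y^*_{v,r}\|_1\le2\kappa(7\kappa)^{r-1}$ for $r\ge1$, and $|U(z)|\le3n\|J\|$.*

From now on assume $\|K\|\le1/100$. An *array* is a family $Y=(Y_{v,r})$ of polynomials with $v\in V$ and $1\le r\le L$. Let $\mathcal D$ be the set of arrays with $\|Y_{v,r}\|_1\le\omega_r$ for all $v,r$. We also write $Y^*$ for the true solution restricted to $r\le L$. It lies in $\mathcal D$ by Lemma 4.3. For an array $e$, define

$$|e_v|_s=\max_r|e_{v,r}|_s/\omega_r,\qquad|e|_s=\max_v|e_v|_s .$$

Let $\Phi(Y)$ be the array given by the right-hand sides of (2) and (3), with $M$ computed from $Y$ as in line 3. Thus $\Phi$ is one level of CP without thresholds and without the limit on set sizes. It is a polynomial map of degree two, so

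$$\Phi(Y^*+e)=\Phi(Y^*)+Te+Q(e),$$

where $T$ is linear and $Q$ is homogeneous quadratic. The next lemma says that $\Phi$ is stable.

**Lemma 4.4.** *For $s\in\{2,4\}$:*

1. *$|\Phi(Y)-\Phi(\bar Y)|_s\le\frac34|Y-\bar Y|_s$ for all $Y,\bar Y\in\mathcal D$.*
2. *$|Te|_s\le\frac34|e|_s$ and $\sum_v|(Te)_v|_s\le\frac34\sum_v|e_v|_s$ for every array $e$.*
3. *$|Q(e)|_4\le|e|_2^2$ for every array $e$.*

The last two lemmas bound the cost and the error of Algorithm 1.

**Lemma 4.5.** *Every level starts with $Y\in\mathcal D$. The deterministic mode never aborts, and the randomized mode aborts with probability at most $nL^2e^{-1/(6\theta)}$. The running time is*

$$\Big(m+\frac1\theta\sum_v\lambda(v)\Big)\cdot\operatorname{polylog}(n/\theta),$$

*in expectation in the randomized mode.*

**Lemma 4.6.** *There is an absolute constant $\theta_0>0$ such that:*

1. *In the deterministic mode, $|\hat U-U(z)|=O(\|J\|\,n\theta)$.*
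2. *In the randomized mode with $\theta\le\theta_0/\sqrt n$, with probability at least $0.9$,*
$$|\hat U-U(z)|=O\big(\|J\|(\sqrt n\,\theta+nL^2\theta^2)\big).$$

Randomization thus helps twice. It reduces $\lambda(v)$ from $d(v)$ to $\sqrt{d(v)}$, as it does in RBS. It also lets us take $\theta\approx\varepsilon/\sqrt n$ in place of $\varepsilon/n$. All proofs are in the appendix.

## 5 Applications

We return to the three settings of Section 1.1.

**The uniqueness regime.** For small degrees we use the following result of Zhang, Liang and Bai [24], which builds on Weitz [22]. For fixed $\Delta$ and $\beta$ with $(\Delta-1)\tanh\beta<1$, there is an FPTAS for Ising models with maximum degree at most $\Delta$, couplings $|J_{uv}|\le\beta$, and arbitrary fields.

**Corollary 5.1.** *Fix $\eta\in(0,1)$. There is an FPTAS for the Ising models that satisfy $(\Delta-1)\tanh(\max_{u,v}|J_{uv}|)\le1-\eta$, where the degree bound $\Delta\ge3$ is part of the input.*

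*Proof.* There are finitely many values $\Delta<4/\eta$, and the result above covers each of them. For $\Delta\ge4/\eta$, the inequality $\operatorname{artanh}y\le y/(1-y)$ gives $|J_{uv}|\le(1-\eta)/(\Delta-2)$. Hence $\|J\|\le(1-\eta)/(1-\eta/2)\le1-\eta/2$, and Theorem 4.1 applies. ∎

For any $\Gamma>1$ and a large enough constant $\Delta$, the coupling $-\Gamma/\Delta$ lies in the hard regime of [10, 17]. So the constant $1$ in the first part of Theorem 4.1 cannot be increased unless NP = RP.

**Long-range interactions.** Let $V$ be a finite subset of $\mathbb Z^D$, and let $|J_{uv}|\le\beta\|u-v\|^{-\alpha}$ with $\alpha>D$. Theorem 4.1 gives an FPTAS for all fixed parameters with $\beta\sum_{y\in\mathbb Z^D\setminus\{0\}}\|y\|^{-\alpha}<1$. If this quantity is at most $1/100$, randomized CP takes $\tilde O(n^2/\varepsilon)$ time, on an input that lists $\binom n2$ couplings.

**Marginal inference.** Fixing some spins changes the fields of the others and does not increase $\|J\|$. The probability of one partial assignment given another is an explicit factor times a ratio of two such partition functions. For $\|J\|\le1-\eta$, Theorem 4.1 therefore approximates every such probability with relative error $\varepsilon$ in deterministic polynomial time.

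## 6 Conclusion

We studied the Ising partition function on graphs of unbounded degree. Thresholded pushes on cumulants give an FPTAS at any fixed gap from the uniqueness threshold. The randomized pushes of RBS give an $\tilde O(n\sqrt m/\varepsilon)$ algorithm for $\|J\|\le1/100$. These results are theoretical, and we report no experiments.

Two problems remain. Our proof gives $C(\eta)=\exp(O(\eta^{-2}))$, and it is open whether the bounds of Theorem 4.2 extend to $\|J\|\le1-\eta$. The method also does not cover hard constraints, so it leaves open the corresponding question for the hard-core model.

## A Appendix

We use the following inequalities throughout:

$$\|FG\|_1\le\|F\|_1\|G\|_1,\qquad\|\partial_uF\|_1\le\|F\|_1,\qquad|F|_4\le|F|_2\le\|F\|_1,$$

$$|FG|_s\le\|F\|_1|G|_s,\qquad|\partial_uF|_s\le s|F|_s,\qquad|FG|_4\le|F|_2|G|_2 .$$

They follow directly from the definitions. For the last one, $(FG)(S)$ is a sum of $2^{|S|}$ terms, each of absolute value at most $2^{|S|}|F|_2|G|_2$.

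We also need

$$\|P_{v,0}\|_1\le5/4,\qquad\|P_{v,r}\|_1\le3\quad(r\ge1).\tag{6}$$

The first bound is $|y|+1-y^2\le5/4$ with $y=\tanh h_v$. For the second, differentiating the partial fraction expansion of $\tanh$ gives, for $r\ge1$,

$$a_{v,r}=(-1)^r\sum_{j\in\mathbb Z}\big(h_v-i\pi(j+\tfrac12)\big)^{-r-1}.$$

Since $h_v$ is real and $\sum_j(j+\frac12)^{-2}=\pi^2$, we get $|a_{v,r}|\le(2/\pi)^{r-1}$. Thus $\|P_{v,r}\|_1\le1+(r+1)(2/\pi)^r\le3$.

Finally, $\sum_{r\ge1}\omega_r=1/8$. So for $Y\in\mathcal D$, the polynomials of line 3 satisfy

$$\|M_u\|_1\le\tfrac54+\tfrac38\le2,\qquad\|G_u\|_1\le5.\tag{7}$$

### A.1 Proof of Proposition 2.1

Put $a=\eta/4$ and $y=\eta^2/32$. For $z\in R_w$ we have $|\operatorname{Im}z|\le y$ and $|\operatorname{Re}z|\,\|J\|\le1-\eta/2$.

For $I\subseteq V$, call complex fields $(g_u)_{u\in I}$ *admissible* if $|\operatorname{Im}g_u|\le y\sum_{u'\notin I}|J_{uu'}|$ for all $u\in I$. Let $Z_I(g)$ be the partition function on $I$ with couplings $zJ$ and fields $g$. We prove two claims for admissible fields by induction on $|I|$.

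1. $Z_I(g)\ne0$.
2. For each $v\in I$, the parts $Z^\pm$ of $Z_I(g)$ with $\sigma_v=\pm1$ satisfy $Z^+/Z^-=e^{2\gamma_v}$ for some $\gamma_v$ with $|\operatorname{Im}\gamma_v|\le a-y$.

The empty set is trivial. Otherwise, $Z^\pm=e^{\pm g_v}Z_{I\setminus\{v\}}(g\pm zJ_{v\cdot})$. Shifting each $g_u$ by $0$ or by $\pm zJ_{uv}$ gives admissible fields on $I\setminus\{v\}$, so $Z^\pm\ne0$.

Pass from $g-zJ_{v\cdot}$ to $g+zJ_{v\cdot}$ one node at a time. The step at $u$ multiplies the partition function by $\cosh(\gamma_u+zJ_{uv})/\cosh(\gamma_u-zJ_{uv})$. Here $\gamma_u$ comes from the induction hypothesis, applied to the current fields with $g_u$ left unshifted. We may therefore take

$$\gamma_v=g_v+\sum_{u\in I\setminus\{v\}}\frac12\int_{-1}^1zJ_{uv}\tanh(\gamma_u+szJ_{uv})\,ds .$$

The arguments of $\tanh$ have imaginary part at most $a<\pi/4$ in absolute value. In that strip, $|\tanh|\le1$ and $|\operatorname{Im}\tanh|\le\tan a\le a(1+\eta/16)$. Hence

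$$|\operatorname{Im}\gamma_v|\le y\|J\|+(1-\eta/2)\tan a\le y+(1-\eta/4)a=a-y .$$

It follows that $Z_I(g)=Z^-(1+e^{2\gamma_v})\ne0$. Taking $I=V$ and $g=h$ proves the proposition. ∎

### A.2 Proof of Proposition 3.1

Summing over $\sigma_v$ first gives Callen's identity,

$$\langle\sigma_v\rangle=\langle\tanh(h_v+X_v)\rangle+x_v\langle\tanh'(h_v+X_v)\rangle .$$

Indeed, with $y=h_v+X_v$ and $x_v^2=0$,

$$\sinh y+x_v\cosh y=(\cosh y+x_v\sinh y)(\tanh y+x_v\tanh'y).$$

Since $|X_v|\le1<\pi/2$, we can expand in powers of $X_v$. This proves (1). Equation (2) is linearity.

Next we show that for every function $g$ of the spins,

$$\langle\sigma_ug\rangle=M_u^*\langle g\rangle+(1-2x_uM^*_u)\,\partial_u\langle g\rangle .\tag{8}$$

Let $p,q,\mu$ be the polynomials obtained from $\langle g\rangle,\langle\sigma_ug\rangle,\langle\sigma_u\rangle$ by setting $x_u=0$. Then

$$\langle g\rangle=\frac{p+x_uq}{1+x_u\mu}=p+x_u(q-p\mu).$$

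Since $\sigma_u^2=1$, the same calculation gives $\langle\sigma_ug\rangle=q+x_u(p-q\mu)$ and $M_u^*=\mu+x_u(1-\mu^2)$. The right-hand side of (8) is therefore

$$\mu p+x_u\big((1-\mu^2)p+\mu(q-p\mu)\big)+(1-2x_u\mu)(q-p\mu)=q+x_u(p-q\mu),$$

as required.

Apply (8) with $g=X_v^r$, multiply by $K_{vu}$, and sum over $u$. This gives (3). Finally, $U(z)$ is the constant term of $\frac12\sum_{u,v}J_{uv}\langle\sigma_u\sigma_v\rangle$, so (8) with $g=\sigma_v$ gives (4). ∎

### A.3 Proof of Lemma 4.3

Call $s\in[0,1]$ *good* if $Z(sz)\neq0$ and, at the parameter $sz$, we have $\|M_v^*\|_1\le2$ for all $v$. By (1) and (6), $s=0$ is good.

At a good point, (2) and (3) give $\|Y^*_{v,1}\|_1\le2\kappa$ and $\|Y^*_{v,r+1}\|_1\le(2\kappa+5\kappa)\|Y^*_{v,r}\|_1$. Then (1) and (6) give the stronger bound

$$\|M_v^*\|_1\le\frac54+\frac{6\kappa}{1-7\kappa}<\frac32 .$$

By continuity, the set of good points is open in $[0,1]$. Also, (4) gives $|U(sz)|\le3n\|J\|$ at every good point.

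Suppose that all points of $[0,s^*)$ are good. Integrating the bound on $U$ shows that $|Z(s^*z)|\ge Z(0)e^{-3n\kappa}>0$. By continuity, $s^*$ is good too. Hence every point of $[0,1]$ is good, and the bounds at $s=1$ are those claimed. ∎

### A.4 Proof of Lemma 4.4

Let $e=Y-\bar Y$. The two values of $M_u$ differ by $\delta_u=\sum_{r=1}^LP_{u,r}e_{u,r}$. By (6),

$$|\delta_u|_s\le\tfrac38|e_u|_s.\tag{9}$$

Component $(v,1)$ of $\Phi(Y)-\Phi(\bar Y)$ is $\sum_uK_{vu}\delta_u$. Its norm divided by $\omega_1=1/16$ is at most $6\sum_u|K_{vu}||e_u|_s$.

Component $(v,r+1)$ is

$$e_{v,1}Y_{v,r}+\bar Y_{v,1}e_{v,r}+\sum_uK_{vu}G_u\,\partial_ue_{v,r}-2\sum_uK_{vu}x_u\delta_u\,\partial_u\bar Y_{v,r},$$

where $G_u$ is computed from $Y$. We divide its norm by $\omega_{r+1}=\omega_r/2$ and use (7) and (9). The result is at most

$$\tfrac14|e_v|_s+10s\|K\|\,|e_v|_s+\tfrac32\sum_u|K_{vu}||e_u|_s .$$

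Since $s\le4$ and $\|K\|\le1/100$, we obtain

$$\big|(\Phi(Y)-\Phi(\bar Y))_v\big|_s\le0.65\,|e_v|_s+6\sum_u|K_{vu}||e_u|_s.\tag{10}$$

Taking the maximum over $v$ proves part 1, with constant $0.71$.

The array $Te$ is given by the same expressions with $Y=\bar Y=Y^*$ and arbitrary $e$. So it also obeys the bound (10). Taking the maximum over $v$ proves the first inequality of part 2. Summing over $v$ and using the symmetry of $K$ proves the second.

For part 3, we have $Q(e)_{v,1}=0$ and

$$Q(e)_{v,r+1}=e_{v,1}e_{v,r}-2\sum_uK_{vu}x_u\delta_u\,\partial_ue_{v,r}.$$

The inequality $|FG|_4\le|F|_2|G|_2$ gives $|Q(e)|_4\le(\frac18+3\|K\|)|e|_2^2\le|e|_2^2$. ∎

### A.5 Proof of Lemma 4.5

Every increment that is added to $Y'_{v,r}$ has absolute value at least $\tau_{v,r}$. By line 9, each level therefore starts with $Y\in\mathcal D$, and each $Y_{v,r}$ has at most $\omega_r/\tau_{v,r}=\lambda(v)/\theta$ nonzero coefficients.

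Consider all increments aimed at $Y'_{v,r}$ before thresholding, including those whose sets overlap or are too large. By (7), their total absolute value is at most $2\|K\|$ if $r=1$, and at most $(\omega_1+5\|K\|)\omega_{r-1}$ if $r\ge2$. In both cases it is at most $\omega_r/2$. In particular, $\Phi$ maps $\mathcal D$ into $\mathcal D$, and the deterministic mode never aborts.

In the randomized mode, the total tested in line 9 is a constant plus a sum of independent variables with values in $\{0,\tau_{v,r}\}$. Its mean is at most $\omega_r/2$ and its variance is at most $\tau_{v,r}\omega_r/2$. By Bernstein's inequality, it exceeds $\omega_r$ with probability at most $\exp(-3\omega_r/(16\tau_{v,r}))\le e^{-1/(6\theta)}$. A union bound over $v$, $r$ and $t$ gives the stated probability.

It remains to bound the cost of a level. The polynomials $M_u$ and $G_u$ have $O(L\lambda(u)/\theta)$ terms, so lines 3–4 are within the bound. Node $v$ receives $O(d(v)+L^2\lambda(v)/\theta)$ pushes. In (5), the second terms of all pushes into $Y'_{v,r}$ sum to $O(\lambda(v)/\theta)$. Every set has size $O(L)$, so with balanced search trees each examined entry costs $\operatorname{polylog}(n/\theta)$. Summing over $v$, $r$ and the $L$ levels proves the lemma. ∎

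### A.6 Proof of Lemma 4.6

**The error recursion.** Let $Y^t$ be the array after $t$ levels, and let $e^t=Y^t-Y^*$. Then $|e^0|_2\le1$, and

$$e^{t+1}=\Phi(Y^t)-\Phi(Y^*)+\xi^t+\zeta^t.\tag{11}$$

Here $\xi^t$ is the error caused by dropping or rounding increments to sets of size at most $L$. The array $\zeta^t$ collects two truncation errors.

The first comes from discarding the coefficients of $\Phi(Y^t)$ on sets of size above $L$. Since $\Phi(Y^t)\in\mathcal D$, its $|\cdot|_2$ norm is at most $2^{-L-1}$.

The second is $\Phi(Y^*)-Y^*$, which is nonzero only because line 3 cuts the series (1) at $r=L$. By (6) and Lemma 4.3, the omitted tail has $\ell_1$ norm at most $\frac38 2^{-L}$. The calculation in A.4, with this tail in place of $\delta_u$, bounds the second error by $6\|K\|2^{-L}$. Altogether, $|\zeta^t|_2\le2^{-L}\le\theta^2$.

We next count the increments to a fixed coefficient $Y'_{v,r}(S)$. An increment from line 5 is determined by a neighbor $u$. One from line 7 is determined by a set $A\subseteq S$. One from line 8 is determined by a neighbor $u$ and a set $A\subseteq S$. Hence

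$$\text{at most }d(v)2^{|S|}\text{ increments are aimed at }Y'_{v,r}(S).\tag{12}$$

**The output.** The value returned in line 11 is a quadratic function of $Y^L$. At $Y^*$ it differs from $U(z)$ by $O(\|J\|n2^{-L})$, again because of the tail of (1). Its linear part at $Y^*$ is

$$\ell(e)=\sum_{u,v}J_{uv}\big(M_u(\emptyset)\,\delta_v(\emptyset)+\tfrac12\delta_v(\{u\})\big),$$

where $M$ is computed from $Y^*$ and $\delta$ is as in A.4. By (7) and (9),

$$|\ell(e)|\le2\|J\|\sum_v|e_v|_4,\qquad \big|\hat U-U(z)-\ell(e^L)\big|=O\big(\|J\|\,n\,(|e^L|_2^2+\theta^2)\big).\tag{13}$$

**Deterministic mode.** Each dropped increment is smaller than $\theta\omega_r/d(v)$, so (12) gives $|\xi^t|_2\le\theta$. By (11) and Lemma 4.4(1),

$$|e^L|_2\le(3/4)^L+4(\theta+\theta^2)=O(\theta),$$

where we used $(3/4)^L\le\theta^3$. Part 1 now follows from (13).

**Randomized mode.** Set $\xi^t=0$ if level $t$ is not executed. Condition on all earlier levels. Then $\xi^t$ has mean zero, and its parts $\xi^t_v$ at different nodes are independent.

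By (12), $\xi^t_{v,r}(S)$ is a sum of at most $d(v)2^{|S|}$ independent centered variables. Each lies in an interval of length $\theta\omega_r/\sqrt{d(v)}$. Summing the variances and applying Hoeffding's inequality gives

$$\mathrm E\big[\xi^t_{v,r}(S)^2\big]\le2^{|S|}\theta^2\omega_r^2,\qquad\Pr\big[|\xi^t_{v,r}(S)|>L\theta\omega_r2^{|S|}\big]\le2e^{-2L^2}.\tag{14}$$

There are at most $L^2(n+1)^{L+1}$ tuples $(t,v,r,S)$ with $|S|\le L$. Also, $L\ge4\log_2n+8\log_2(1/\theta_0)$ and $n\le\theta^{-2}$. For small $\theta_0$, a union bound and Lemma 4.5 show that with probability at least $0.95$ there is no abort and $|\xi^t|_2\le L\theta$ for all $t$. On this event, (11) and Lemma 4.4(1) give

$$|e^t|_2\le(3/4)^t+8L\theta.\tag{15}$$

We now linearize (11) and unroll it:

$$e^L=\sum_{t<L}T^{L-1-t}\xi^t+\Big[T^Le^0+\sum_{t<L}T^{L-1-t}\big(Q(e^t)+\zeta^t\big)\Big].$$

By (15) and Lemma 4.4(3), $|Q(e^t)|_4\le2(3/4)^{2t}+128L^2\theta^2$. By Lemma 4.4(2), the bracket then has $|\cdot|_4$ norm $O((3/4)^L+L^2\theta^2)=O(L^2\theta^2)$. So on the same event, (13) yields

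$$\hat U-U(z)=\Xi+O(\|J\|\,nL^2\theta^2),\qquad\text{where }\Xi=\sum_{t<L}\sum_v\ell\big(T^{L-1-t}\xi^t_v\big).$$

Here $\xi^t_v$ is viewed as an array that vanishes at all nodes other than $v$.

It remains to bound $\Xi$, which we do without conditioning on the event above. Fix $t$ and $v$, and put $j=L-1-t$. The maps $\ell$ and $T$ are not random, so

$$\ell(T^j\xi_v)=\sum_{r,S}b_{r,S}\,\xi_{v,r}(S)$$

for fixed numbers $b_{r,S}$. By (13) and the second inequality of Lemma 4.4(2), every array $\xi_v$ supported at $v$ satisfies $|\ell(T^j\xi_v)|\le2\|J\|(3/4)^j|\xi_v|_2$. Choosing the signs of its coefficients to match those of $b_{r,S}$ gives

$$\sum_{r,S}|b_{r,S}|\,\omega_r2^{|S|}\le2\|J\|(3/4)^j .$$

By (14) and Minkowski's inequality, $\mathrm E[\ell(T^j\xi^t_v)^2]\le4\|J\|^2(9/16)^j\theta^2$.

The terms of $\Xi$ have mean zero and are uncorrelated. Across levels they are martingale differences, and within a level they are conditionally independent. Hence $\mathrm E[\Xi^2]\le10\|J\|^2n\theta^2$. By Chebyshev's inequality, $|\Xi|\le15\|J\|\sqrt n\,\theta$ with probability at least $0.95$. This proves part 2. ∎

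### A.7 Proof of Theorem 4.1

By Proposition 2.1, it suffices to prove the general statement. We follow the interpolation method [3], and use CP to supply the Taylor coefficients.

**A change of variable.** Let

$$\alpha=1-e^{-1/w},\qquad b=(1-e^{-1-1/w})/\alpha>1,\qquad\varphi(t)=-w\log(1-\alpha t).$$

Then $\varphi(0)=0$ and $\varphi(1)=1$. For $|t|\le b$, the number $1-\alpha t$ has positive real part and absolute value in $[e^{-1-1/w},2]$. Thus $\varphi(t)\in R_w$, and in particular $|\varphi(t)|\le4$.

It follows that

$$f(t)=\log\frac{Z(\varphi(t))}{Z(0)}=\sum_{k\ge1}f_kt^k$$

is analytic on the disk $|t|\le b$. Our goal is to approximate $f(1)$. Since $|Z(z)|\le Z(0)e^{|z|n\Gamma/2}$, we have $\operatorname{Re}f\le2n\Gamma$ on this disk. Carathéodory's coefficient inequality then gives

$$|f_k|\le4n\Gamma b^{-k}.\tag{16}$$

**Computing the coefficients.** Let $\rho=1/(200\Gamma)$, and let $t_j=\rho e^{2\pi ij/N}$ for $0\le j<N$. We have $|\varphi(t_j)|\le2\rho$, so $\|\varphi(t_j)J\|\le1/100$. By Lemmas 4.5 and 4.6, deterministic CP computes each $U(\varphi(t_j))$ with additive error $\varepsilon'$ in time polynomial in $n\Gamma/\varepsilon'$. Since $|t_j\varphi'(t_j)|\le1$, this also gives

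$$t_jf'(t_j)=t_j\varphi'(t_j)\,U(\varphi(t_j))$$

with error at most $\varepsilon'$.

For $1\le k<N$,

$$\frac1N\sum_{j}t_j^{-k}\cdot t_jf'(t_j)=kf_k+\sum_{l\ge1}(k+lN)f_{k+lN}\,\rho^{lN}.$$

By (16), the last sum is $O(n\Gamma N\rho^N)$. We thus obtain each $f_k$ with error at most $\varepsilon'\rho^{-N}+O(n\Gamma N\rho^N)$. The sum of these estimates differs from $f(1)$ by at most

$$N\varepsilon'\rho^{-N}+O(n\Gamma N^2\rho^N)+\frac{4n\Gamma b^{-N}}{1-1/b}.$$

Choose $N=O_{\Gamma,w}(\log(n/\varepsilon))$ so that each of the last two terms is at most $\varepsilon/3$, and set $\varepsilon'=\varepsilon\rho^N/(3N)$. Then $1/\varepsilon'=(n/\varepsilon)^{O_{\Gamma,w}(1)}$, so the total time is polynomial. Adding $\log Z(0)$ gives the required estimate.

**Precision.** Exact arithmetic is not needed. The deterministic analysis in A.6 tolerates a further error of $\theta$ per level in the $|\cdot|_2$ norm, and the mass bound in A.5 has a factor of two to spare. Numbers with $\operatorname{polylog}(n/\theta)$ bits therefore suffice, and the algorithm is polynomial in the bit model as well. ∎

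### A.8 Proof of Theorem 4.2

By Lemma 4.3, $U$ is analytic on the disk $|z|\le2$ and satisfies $|U|\le n$ there. Its $k$-th Taylor coefficient is thus at most $n2^{-k}$ in absolute value.

The $q$-point Gauss–Legendre rule on $[0,1]$ has positive weights that sum to $1$, and it is exact for polynomials of degree below $2q$. It therefore approximates $\int_0^1U(z)\,dz$ with error at most $4n4^{-q}$. Take $q=O(\log(n/\varepsilon))$ so that this error is at most $\varepsilon/2$. It then suffices to estimate $U$ with error $\varepsilon/2$ at $q$ real points of $[0,1]$.

In the deterministic mode, take $\theta=c\varepsilon/n$ for a small constant $c$. Lemma 4.6(1) gives the required error. Since $\sum_vd(v)=2m+n=O(m)$, Lemma 4.5 gives total time $\tilde O(mn/\varepsilon)$.

In the randomized mode, take $\theta=c\varepsilon/(\sqrt n\log(n/\varepsilon))$. By Lemma 4.6(2), one run has error at most $\varepsilon/2$ with probability at least $0.9$. At each point we use the median of $O(\log q)$ independent runs. All $q$ estimates are then accurate with probability at least $2/3$.

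By the Cauchy–Schwarz inequality,

$$\sum_v\sqrt{d(v)}\le\sqrt{n(2m+n)}=O(\sqrt{mn}).$$

Lemma 4.5 bounds the expected total time by $\tilde O(m+n\sqrt m/\varepsilon)$. Since $m\le n^2$, this is $\tilde O(n\sqrt m/\varepsilon)$. ∎
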